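# Limits of Aspherical Manifolds under a Lower Curvature Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact Gromov–Hausdorff limit of closed aspherical $n$-manifolds $M_i$. Suppose that $\sec_{M_i}\ge-1$, or that $\mathrm{Ric}_{M_i}\ge-(n-1)$ and all points are local rewinding Reifenberg points. We prove that the universal covers subconverge to a contractible manifold and that $X$ is a discrete quotient of a contractible manifold. If $\pi_1(M_i)$ is of type $\mathcal A_s$, then $X$ is an aspherical manifold. This settles two conjectures of Rong, previously known under the sectional curvature bound only for nilmanifolds and in low dimensions. Most of the argument needs only the Ricci bound. For example, under that bound alone, a limit of tori which is a manifold is a torus.

## 0. Introduction

Let $M_i$ be closed connected aspherical Riemannian $n$-manifolds, $n\ge2$, converging in the Gromov–Hausdorff (GH) sense, with

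$$M_i\xrightarrow{\rm GH}X,\qquad \mathrm{Ric}_{M_i}\ge-(n-1),\qquad \mathrm{diam}(M_i)\le D. \tag{0.1}$$

The sequence may or may not collapse. We ask whether $X$ is a manifold, and whether it is aspherical. The model result assumes a two-sided bound.

**Theorem 0.2** ([Fu]). *If $|\sec_{M_i}|\le1$, then $X$ is an aspherical orbifold, that is, the quotient of a contractible manifold by a properly discontinuous group.*

A point $x$ of a metric space is a $(\delta,\rho)$-*Reifenberg point* (RP) of dimension $n$ if, for $0<s<\rho$, the ball $B_s(x)$ is within GH-distance $\delta s$ of an $s$-ball in $\mathbb R^n$. A point $x\in M_i$ is a $(\delta,\rho)$-*local rewinding Reifenberg point* (LRRP) if its lift to the universal cover of $B_\rho(x)$ is a $(\delta,\rho)$-RP. Rong [Ro] proposed replacing the two-sided bound by either of these conditions:

(0.3.1) $\sec_{M_i}\ge-1$.

(0.3.2) Every point of $M_i$ is a $(\delta,\rho)$-LRRP, where $\rho>0$ and $\delta\le\delta(n)$ are fixed.

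**Theorem 0.4** ([BNS] for tori, [Ro] for nilmanifolds). *Under (0.3.1), a limit of tori is homeomorphic to a torus, and a limit of nilmanifolds is homeomorphic to a nilmanifold. Under (0.3.2), a limit of nilmanifolds is diffeomorphic to a nilmanifold.*

Flat Klein bottles can collapse to an interval, so a manifold limit requires a condition on $\Gamma_i=\pi_1(M_i)$.

**Definition 0.5** ([Ro]). A subgroup is *virtually normal* if its normalizer has finite index. A finitely generated group $\Gamma$ is of *type $\mathcal A_s$* if, for every virtually nilpotent normal subgroup $\Lambda$, all finite subgroups of $\Gamma/\Lambda$ are virtually normal.

Finitely generated nilpotent groups are of this type. After passing to a subsequence, the universal covers converge equivariantly:

$$(\tilde M_i,\tilde p_i,\Gamma_i)\xrightarrow{\rm eqGH}(\tilde X,\tilde p,G),\qquad X=\tilde X/G. \tag{0.6}$$

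**Conjecture 0.7** ([Ro, Conjectures 0.7 and 0.13]). Under (0.3.1) or (0.3.2), $\tilde X$ is a contractible manifold, and $X$ is an aspherical manifold if $\Gamma_i$ is of type $\mathcal A_s$. Under (0.3.2) these manifolds are differentiable and their points are Reifenberg points.

Rong reduced the assertion about $X$ to the existence of singular nilpotent fibrations. Wang [Wa3] has since constructed topological singular fibrations under (0.3.2), and reports a proof of the Riemannian case by Cheng, Xu and Zhang. That half of the conjecture is thus within reach of Rong's reduction. We know of no such fibration under (0.3.1).

Let $G_0$ be the identity component of the Lie group $G$. Put

$$Y=\tilde X/G_0,\qquad Q=\text{the image of }G\text{ in }\mathrm{Isom}(Y).$$

Then $Q$ is discrete and $X=Y/Q$. For large $i$ there is a natural epimorphism $\Gamma_i\to Q$ whose kernel $\Lambda_i$ is virtually nilpotent (subsection 1.2). We write $\Psi(\delta|n)$ for a function tending to $0$ with $\delta$ for fixed $n$.

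Our main result proves Conjecture 0.7. It also removes the upper curvature bound from Theorem 0.2, with no hypothesis on $\Gamma_i$.

**Theorem A** (Aspherical limits). *Assume (0.1), and either (0.3.1) or (0.3.2).*

(A1) *$\tilde X$ and $Y$ are contractible topological manifolds. Thus $X=Y/Q$ is an aspherical orbifold in the sense of Theorem 0.2.*

(A2) *$Q$ acts freely if and only if it is torsion free, and this holds when $\Gamma_i$ is of type $\mathcal A_s$. In that case $X$ is a closed aspherical manifold with $\pi_1(X)\cong\Gamma_i/\Lambda_i$.*

(A3) *Under (0.3.2) there is $\rho'>0$ such that all points of $\tilde X$ are $(\delta,\rho')$-RP. All points of $Y$, and of $X$ when $Q$ acts freely, are $(\Psi(\delta|n),\rho')$-RP. These spaces are bi-Hölder homeomorphic to smooth Riemannian manifolds.*

Under (0.1) alone the conclusion fails. Zhou [Zh] found limits of $n$-tori, $n\ge4$, that are not manifolds, and Example 4.1 gives a limit of tori that is not aspherical. The next theorem shows that local singularities of $Y$ are the only obstruction.

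Here "dim" is covering dimension and "rank" is Hirsch rank. A *generalized manifold* is a finite-dimensional ANR with the local integral homology of a Euclidean space.

**Theorem B** (Ricci curvature only). *Assume (0.1).*

(B1) *$G_0$ is a simply connected nilpotent Lie group acting freely, $Y$ is simply connected, and $\tilde X$ is homeomorphic to $Y\times\mathbb R^k$. For large $i$,*
$$k=\dim G_0=\operatorname{rank}\Lambda_i=n-\dim X.$$

(B2) *No nontrivial finite subgroup of $Q$ is virtually normal. Hence, if $\Gamma_i$ is of type $\mathcal A_s$, then $Q$ is torsion free and $Y$ is the universal cover of $X$.*

(B3) *If $Y$ is a generalized manifold, then $Y$ and $\tilde X$ are contractible.*

Zamora [Za1] proved that collapse forces a nontrivial abelian normal subgroup in $\Gamma_i$. Part (B1) computes the drop in dimension exactly.

**Corollary 0.8.** *Assume (0.1), that $\Gamma_i$ is of type $\mathcal A_s$, and that $X$ is a topological manifold. Then $X$ is aspherical. If $\Gamma_i$ is nilpotent (respectively abelian), then $X$ is homeomorphic to a nilmanifold (respectively a torus).*

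The next result extends [Ro, Theorem C] from $n=3$ to all $n$. For general two-dimensional collapsed limits see [BD], which we do not use.

**Theorem C.** *Assume (0.1) and $m=\dim X\le2$. Then $Y$ is homeomorphic to $\mathbb R^m$. If $\Gamma_i$ is of type $\mathcal A_s$, then $X$ is a point, a circle, or a closed aspherical surface.*

**Remark 0.9.** The following points are left open.

- Theorem C fails for $m\ge4$ by [Zh]. We do not decide the case $m=3$.
- In (A1) we do not assert that the finite isotropy groups act locally linearly.
- Rong's formulation keeps the constant $\delta$ on $X$, whereas we obtain $\Psi(\delta|n)$.

The proofs use neither fibrations nor the non-collapsed finite covers of [BNS] and [Za2]. Set $m=n-\operatorname{rank}\Lambda_i$. The compactly supported cohomology of $\tilde M_i/\Lambda_i$ begins in degree $m$, with a class that comes from the fixed group $Q$. This class therefore survives on $Y$. Its existence excludes tori in $G_0$, and its indivisibility excludes virtually normal torsion in $Q$. Together with Poincaré duality it forces $Y$ to be acyclic. A blow-up argument then shows that $Y$ is a manifold under (0.3.1) or (0.3.2).

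Section 1 collects the tools. Section 2 proves Theorem B and Corollary 0.8, Section 3 proves Theorem A, and Section 4 proves Theorem C.

## 1. Preliminaries

### 1.1. Ricci limit spaces

For an isometry $g$, put $\|g\|_{x,r}=\max\{d(gz,z):z\in\bar B_r(x)\}$.

**Theorem 1.1.** *Let $Z$ be a pointed GH-limit of complete $n$-manifolds with $\mathrm{Ric}\ge-(n-1)$.*

(1.1.1) *$\mathrm{Isom}(Z)$ is a Lie group [CoN], $Z$ is semi-locally simply connected [Wa1], and geodesics in $Z$ do not branch [De]. In particular, the fixed set of a nontrivial isometry is nowhere dense.*

*Suppose also that the unit balls at the base points have volume at least $v>0$.*

(1.1.2) ([Co], [CC]) *Volumes converge, and $Z$ is an $n$-manifold outside a closed set of Hausdorff dimension at most $n-2$. A ball of almost Euclidean volume at a small scale has a smaller concentric ball consisting of Reifenberg points.*

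(1.1.3) ([CC]) *Each tangent cone is a metric cone $\mathbb R^s\times C(\Sigma)$, where $C(\Sigma)$ contains no line. If $s\ge n-1$, it is $\mathbb R^n$. If $s=n-2$, then $\Sigma$ is a circle.*

(1.1.4) ([PR]) *There is $\epsilon_0(n,v)>0$ such that a group of isometries of $Z$ is trivial if all its elements satisfy $\|g\|_{z,1}\le\epsilon_0$ at the base point $z$.*

We also use the Reifenberg theorem of [CC, Appendix 1]. A complete space whose points are all $(\delta,\rho)$-RP, with $\delta\le\delta(n)$, is bi-Hölder homeomorphic to a smooth Riemannian manifold. In its local form, an open set of such points is a topological manifold.

**Theorem 1.2** ([Gr]; see [Ro, Theorem 0.9]). *Under (0.1), all unit balls in $\tilde M_i$ have volume at least $v(n,D)>0$.*

So all of Theorem 1.1 applies to $\tilde X$.

### 1.2. Equivariant convergence

Write $|\gamma|=d(\gamma\tilde p_i,\tilde p_i)$. We pass to subsequences freely.

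**Theorem 1.3** ([KW]). *There are $\epsilon(n),C(n)>0$ such that any subgroup of $\Gamma_i$ generated by elements with $|\gamma|<\epsilon(n)$ has a nilpotent subgroup of index at most $C(n)$ and step at most $n$.*

**Theorem 1.4** ([FY, Theorem 3.10]; cf. [CRX, Lemma 1.10]). *For large $i$ there are epimorphisms $\theta_i:\Gamma_i\to G/G_0$ with two properties. If $\gamma_i\to g$ along a subsequence, then eventually $\theta_i(\gamma_i)=gG_0$. The kernel $H_i$ is generated by elements with $|\gamma|\le R$, where $R$ is independent of $i$.*

Let $G_1$ be the kernel of $G\to Q$. Since $G/G_0$ acts properly on $Y$, the group $G_1/G_0$ is finite. Put

$$\Lambda_i=\theta_i^{-1}(G_1/G_0),\qquad \hat M_i=\tilde M_i/\Lambda_i .$$

Then $H_i\to G_0$, $\Lambda_i\to G_1$ and $\Gamma_i/\Lambda_i=Q$. The manifolds $\hat M_i$ converge to $Y$, so $Y$ is a Ricci limit space. For each $q\in Q$, the isometry $q$ of $\hat M_i$ converges to the isometry $q$ of $Y$.

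Realize this pointed convergence in a proper metric space

$$\mathcal Z=Y\sqcup\bigsqcup_i\hat M_i ,$$

in which each $\hat M_i$ is open and closed. The group $Q$ acts on $\mathcal Z$ by homeomorphisms. The action is proper by Theorem 1.4, and cocompact by the diameter bound.

Choose representatives of the $Q$-orbits of $\hat M_i$ within distance $D$ of the base point. Send each to a nearest point of $Y$, and extend equivariantly. This defines maps $\varphi_i:\hat M_i\to Y$, not necessarily continuous, with these properties:

- On bounded subsets of $\mathcal Z$ they move points by $o(1)$.
- Preimages of bounded sets are bounded uniformly in $i$.
- By equivariance, their images are $o(1)$-dense, and they distort distances by $o(1)$, uniformly on pairs whose distance in the source or target is at most $1$.

The next lemma is essentially known. For (1.5.2) compare [Ro, Lemma 3.2] and [NPZ, Lemma 5.2], and for (1.5.3) compare [Wa2].

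**Lemma 1.5.**

(1.5.1) *For every $\epsilon>0$ and large $i$, $\Lambda_i$ is generated by elements with $|\gamma|<\epsilon$. Hence it is finitely generated and virtually nilpotent.*

(1.5.2) *$G_0$ is nilpotent. If $T$ is its maximal compact subgroup, a central torus, then $\dim G_0/T\ge\operatorname{rank}\Lambda_i$.*

(1.5.3) *$Y$ is simply connected.*

*Proof.* (1.5.1) The group $G_0$ is connected, and every coset of $G_0$ in $G_1$ contains an element fixing $\tilde p$. So $G_1$ is generated by elements moving $\tilde p$ by less than $\epsilon/2$.

By Theorem 1.4, $\Lambda_i$ has generators of uniformly bounded displacement. Any sequence $\gamma_i$ of these subconverges to a product of such small elements of $G_1$. Approximating each factor in $\Lambda_i$ writes $\gamma_i$ as a product of elements with $|\gamma|<\epsilon$, one of which absorbs the error. Now apply Theorem 1.3.

(1.5.2) Choose nilpotent subgroups $N_i<H_i$ of bounded index and of step at most $n$. They have generators of bounded displacement. Their limit is closed and of finite index in $G_0$, so it equals $G_0$. Thus $G_0$ is nilpotent. We may assume that $h=\operatorname{rank}N_i\le n$ is constant.

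Each factor of the lower central series of $N_i$ is generated by iterated commutators of the generators. These have displacement at most a fixed $R'$. In each factor choose a maximal independent set of them, and adjoin its members one at a time. We obtain normal subgroups

$$A_i^1<B_i^1\le A_i^2<\dots\le A_i^h<B_i^h,$$

where $B_i^j/A_i^j\cong\mathbb Z$ is generated by an element $u=u_i^j$ with $|u|\le R'$. Let $A^j,B^j<G_0$ be the limits.

The function $t\mapsto d(u^t\tilde p_i,A_i^j\tilde p_i)$ on $\mathbb Z$ is unbounded and has increments at most $R'$. Hence for every $s$ there is $b_i\in B_i^j$ with

$$|b_i|=d(b_i\tilde p_i,A_i^j\tilde p_i)\in[s,s+R'].$$

Passing to the limit shows that $B^j/A^j$ is noncompact. The same holds for the images of these groups in the simply connected nilpotent group $G_0/T$.

A closed subgroup of $G_0/T$ is cocompact in its Malcev hull, the smallest connected closed subgroup containing it [Ra, Chapter II]. So the dimension of the hull increases strictly from $A^j$ to $B^j$ for each $j$. This gives $\dim G_0/T\ge h$.

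(1.5.3) By (1.1.1) and cocompactness, there is $r>0$ such that loops in $r$-balls of $Y$ are null-homotopic in $Y$. Subdivide a loop in $\hat M_i$ finely, apply $\varphi_i$, and join consecutive points by geodesics. For large $i$ this defines an epimorphism $\Lambda_i=\pi_1(\hat M_i)\to\pi_1(Y)$, as in [SW]. It kills loops shorter than $r/10$, so it is trivial by (1.5.1). ∎

### 1.3. Dimension and cohomology

We use standard dimension theory for locally compact separable metric spaces [En]. This includes the countable sum theorem, the bound $\dim\le\dim_H$, the formula $\dim(A\times\mathbb R^k)=\dim A+k$, and the invariance of dimension under open finite-to-one maps. A closed nowhere dense subset of an $n$-manifold has dimension at most $n-1$. With (1.1.2), this gives

$$\dim\tilde X=n,\qquad \dim A\le n-1\quad\text{for closed nowhere dense }A\subset\tilde X. \tag{1.6}$$

Cohomology of spaces means sheaf cohomology [Br], with coefficients in a field $\mathbb F$ unless stated otherwise. Compactly supported cohomology, with coefficients in any sheaf, vanishes above the dimension.

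**Lemma 1.7.** *Let a discrete group $P$ act properly and cocompactly on a locally compact metrizable space $Z$. There is a homomorphism*
$$\iota_Z:H^*(P;\mathbb FP)\to H_c^*(Z)$$
*such that $f^*\iota_{Z'}=\iota_Z$ for every continuous equivariant map $f:Z\to Z'$ of such spaces.*

*Suppose that $Z=\tilde M/\Lambda$ and $P=\Gamma/\Lambda$, where $M$ is a closed aspherical manifold with fundamental group $\Gamma$. Then $H^*_c(Z)=H^*(\Gamma;\mathbb FP)$, and $\iota_Z$ is inflation.*

*Proof.* Use equivariant sheaf cohomology with coefficients $\mathbb FP$ [Gk, Chapter V]. Let $\pi:Z\to Z/P$ be the projection. There is a spectral sequence

$$H^s(Z/P;\mathcal H^t)\Rightarrow H_P^{s+t}(Z;\mathbb FP),$$

in which $\mathcal H^t$ has stalks $H^t(P_z;\mathbb FP)$. These vanish for $t>0$, because $P_z$ is finite and $\mathbb FP$ is free over it.

Taking the coefficient of the identity element identifies $\mathcal H^0$ with $\pi_!\mathbb F$. Since $Z/P$ is compact and $\pi$ has discrete fibers, we get a natural isomorphism $H^*_P(Z;\mathbb FP)\cong H_c^*(Z)$. Define $\iota_Z$ as the map induced by $Z\to\mathrm{pt}$.

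For a free action, equivariant cohomology is the cohomology of the quotient with local coefficients. This gives the last assertion. ∎

## 2. Proofs of Theorem B and Corollary 0.8

### 2.1. A class that survives in the limit

The first lemma uses a spectral sequence argument familiar from the theory of duality groups (cf. [Bi]).

**Lemma 2.1.** *Let $M$ be a closed aspherical $n$-manifold. Let $\Lambda\lhd\Gamma=\pi_1(M)$ be finitely generated and virtually nilpotent, of rank $h$. Put $P=\Gamma/\Lambda$, $\hat M=\tilde M/\Lambda$ and $m=n-h$. Then $H_c^j(\hat M)=0$ for $j<m$, and*
$$\iota_{\hat M}:H^m(P;\mathbb FP)\to H_c^m(\hat M)$$
*is an isomorphism of one-dimensional vector spaces.*

*Proof.* Since $\Lambda$ is torsion free, it is the fundamental group of a closed infra-nilmanifold of dimension $h$. Poincaré duality on $\hat M$ gives

$$H^j_c(\hat M)\cong H_{n-j}(\Lambda;\mathbb F^w),$$

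where $w$ is the orientation character of $\hat M$. This vanishes for $j<m$.

Consider the Hochschild–Serre spectral sequence

$$E_2^{s,t}=H^s(P;H^t(\Lambda;\mathbb FP))\Rightarrow H^{s+t}(\Gamma;\mathbb FP)=H_c^{s+t}(\hat M).$$

Because $\Lambda$ has a finite classifying space, $H^t(\Lambda;\mathbb FP)=H^t(\Lambda;\mathbb F)\otimes\mathbb FP$ with the diagonal action. This is a free $\mathbb FP$-module of finite rank. So $E_2^{s,t}$ is a finite sum of copies of $H^s(P;\mathbb FP)$.

Let $s_0\le\infty$ be the first degree in which $H^*(P;\mathbb FP)$ is nonzero. All columns with $s<s_0$ vanish, so inflation is an isomorphism in degrees at most $s_0$. The vanishing proved above forces $s_0\ge m$. Hence $\iota_{\hat M}$ is an isomorphism in degree $m$.

It remains to find the dimension. Let $\Lambda'$ be the maximal nilpotent normal subgroup of $\Lambda\cap\ker w_1(M)$. It is normal in $\Gamma$ and has finite index in $\Lambda$. The manifold $\tilde M/\Lambda'$ is orientable and homotopy equivalent to a closed $h$-dimensional nilmanifold, so $H_c^m(\tilde M/\Lambda')\cong\mathbb F$. By the part already proved, $H^m(P';\mathbb FP')\cong\mathbb F$ for $P'=\Gamma/\Lambda'$.

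The kernel $K$ of $P'\to P$ is finite. We have $H^t(K;\mathbb FP')=0$ for $t>0$, and $(\mathbb FP')^K\cong\mathbb FP$. Therefore $H^m(P;\mathbb FP)\cong H^m(P';\mathbb FP')\cong\mathbb F$. ∎

Return to (0.1). We may assume that $h=\operatorname{rank}\Lambda_i$ is constant, and we set $m=n-h$.

The closed subsets $\mathcal Z_l=Y\cup\bigcup_{i\ge l}\hat M_i$ of $\mathcal Z$ decrease to $Y$. By continuity of compactly supported cohomology,

$$H_c^*(Y)=\varinjlim_l H_c^*(\mathcal Z_l).$$

Thus any $\beta\in H_c^*(Y)$ extends to some $\mathcal Z_l$, and the extension restricts to classes $\beta_i\in H_c^*(\hat M_i)$. Two extensions give the same $\beta_i$ for large $i$. In this sense, $\beta\mapsto\beta_i$ is linear and commutes with each element of $Q$.

**Proposition 2.2.** *Let $P<Q$ have finite index, and let $0\ne a\in H^m(P;\mathbb FP)$. Put $\alpha=\iota_Y(a)\in H^m_c(Y)$. Then $\alpha_i$ generates $H_c^m(\hat M_i)\cong\mathbb F$ for large $i$. In particular, $H_c^m(Y)\neq0$.*

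*Proof.* The class $\iota_{\mathcal Z}(a)$ extends $\alpha$, so $\alpha_i=\iota_{\hat M_i}(a)$. Apply Lemma 2.1 to the closed aspherical manifold $\hat M_i/P$. The same lemma shows that a nonzero $a$ exists. ∎

### 2.2. Proof of (B1)

Let $b=\dim G_0/T$, so that $b\ge h$ by (1.5.2). The group $G_0/T$ has no nontrivial compact subgroup. Hence its proper action on $\tilde X/T$ is free. By the slice theorem [Pa], $\tilde X/T\to Y$ is a principal bundle. Its group is contractible, so

$$\tilde X/T\cong Y\times\mathbb R^b.$$

Proposition 2.2 now gives $H_c^{m+b}(\tilde X/T)\ne0$. Therefore

$$\dim\tilde X/T\ge m+b\ge n. \tag{2.3}$$

Suppose that $T\neq1$. For each of the countably many closed subgroups $K\le T$, let $\tilde X_K$ be the set of points with isotropy group exactly $K$. This set is locally closed, and hence $\sigma$-compact.

If $K\ne T$, then $\tilde X_K\to\tilde X_K/T$ is a principal bundle with group $T/K$ of positive dimension. So $\dim\tilde X_K/T\le n-1$. If $K=T$, the same bound follows from (1.1.1) and (1.6). The countable sum theorem gives $\dim\tilde X/T\le n-1$, contradicting (2.3).

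Thus $T=1$, the group $G_0$ acts freely, and $\tilde X\cong Y\times\mathbb R^b$. We obtain

$$n=\dim Y+b\ge m+h=n.$$

So $b=h$ and $\dim Y=m$. Finally, $\dim X=\dim Y$, because $Y\to X$ is locally the quotient by a finite group. Together with (1.5.3), this proves (B1). ∎

### 2.3. Proof of (B2)

Suppose that $Q$ has a nontrivial finite virtually normal subgroup. Choose an element $g$ of prime order $p$ in it. The centralizer $P$ of $g$ has finite index in $Q$. Take $\mathbb F=\mathbb F_p$, and let $a$ and $\alpha$ be as in Proposition 2.2.

The group $P$ acts properly and cocompactly on $\bar Y=Y/\langle g\rangle$, and the projection $\pi:Y\to\bar Y$ is equivariant. By Lemma 1.7,

$$\alpha=\pi^*\bar\alpha,\qquad \bar\alpha=\iota_{\bar Y}(a).$$

Let $A\subset Y$ be the fixed set of $g$. Since $Q$ acts effectively, $A$ is nowhere dense by (1.1.1). Applying (1.6) to $A\times\mathbb R^k\subset\tilde X$ gives $\dim A\le m-1$.

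Put $U=Y\setminus A$ and $\bar U=\pi(U)$. Since $H_c^m(A)=0$, the map $H_c^m(\bar U)\to H_c^m(\bar Y)$ is onto.

The map $U\to\bar U$ is a $p$-fold covering, and summation over its fibers is a surjection of sheaves $\pi_*\mathbb F\to\mathbb F$. Since $\dim\bar U\le m$, the induced transfer $\mathrm{tr}:H^m_c(U)\to H_c^m(\bar U)$ is also onto. Moreover $\pi^*\mathrm{tr}=\sum_{j=0}^{p-1}(g^j)^*$. Consequently

$$\alpha=\sum_{j=0}^{p-1}(g^j)^*\beta\qquad\text{for some }\beta\in H_c^m(Y).$$

An element of order $p$ acts trivially on $H_c^m(\hat M_i)\cong\mathbb F_p$. Hence $\alpha_i=p\beta_i=0$ for large $i$, contradicting Proposition 2.2.

If $\Gamma_i$ is of type $\mathcal A_s$, every finite subgroup of $Q=\Gamma_i/\Lambda_i$ is virtually normal, and hence trivial. The isotropy groups of $Q$ are finite, so $Q$ acts freely on the simply connected space $Y$. ∎

### 2.4. Proofs of (B3) and Corollary 0.8

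*Proof of (B3).* The space $Y$ is locally contractible, and uniformly so because $Q$ acts cocompactly by isometries. Lift to $\hat M_i$ a triangulation of $M_i$ with mesh tending to zero. Apply $\varphi_i$ to the vertices and extend over the skeleta. For large $i$ this gives continuous maps

$$f_i:\hat M_i\to Y,\qquad \sup d(f_i,\varphi_i)\to0.$$

Together with the identity of $Y$, these maps form a proper continuous retraction $\mathcal Z_l\to Y$. It follows that $\beta_i=f_i^*\beta$ for every $\beta\in H^*_c(Y)$ and large $i$.

We now run the classical argument for maps of degree one. Since $Y$ is simply connected, it is orientable. It therefore satisfies Poincaré duality [Br, Chapter V]:

$$H_c^j(Y)\cong H_{m-j}(Y;\mathbb F).$$

In particular, the class $\alpha$ of Proposition 2.2, with $P=Q$, generates $H_c^m(Y)\cong\mathbb F$.

Suppose that $0\ne\beta\in H_c^j(Y)$ with $j<m$. By duality there is $\eta\in H^{m-j}(Y)$ with $\beta\cup\eta=\alpha$. Lemma 2.1 gives $f_i^*\beta=0$, so

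$$\alpha_i=f_i^*\beta\cup f_i^*\eta=0.$$

This contradicts Proposition 2.2.

Thus the reduced homology of $Y$ vanishes over every field, and hence over $\mathbb Z$. A simply connected acyclic ANR is contractible. So $Y$ and $\tilde X\cong Y\times\mathbb R^k$ are contractible. ∎

*Proof of Corollary 0.8.* By (B2), $Y$ is the universal cover of $X$, so it is a manifold. By (B3), $X$ is aspherical, with fundamental group $Q$.

If $\Gamma_i$ is nilpotent or abelian, so is $Q$. Then $X$ is homotopy equivalent to a nilmanifold or a torus. It is homeomorphic to that manifold by [FH] in dimensions at least five, by [FQ] in dimension four, and by geometrization and the classification of surfaces in lower dimensions. ∎

## 3. Proof of Theorem A

By (B3), the main task left is to show that $Y$ is a manifold. Free quotients of manifolds need not be manifolds, so a geometric argument is required.

### 3.1. The orbit space at small scales

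Call a family $\mathcal C$ of pointed proper length spaces $(C,o)$ *admissible* if it has the following properties.

- It is compact in the pointed GH-topology.
- Each member is a cone $\mathbb R^s\times C(\Sigma)$ with vertex $o$, where $C(\Sigma)$ contains no line.
- There is $\epsilon_0>0$ such that no member has a nontrivial group of isometries all of whose elements satisfy $\|g\|_{o,1}\le\epsilon_0$.

The family $\{\mathbb R^n\}$ is admissible. By Theorem 1.1, so is the family of tangent cones at a point of $\tilde X$. If $\mathcal C$ is admissible, so is $\mathcal C'=\{C':\mathbb R\times C'\in\mathcal C\}$.

An isometry $g$ of such a cone is an isometry $A$ fixing $o$, followed by a translation of the Euclidean factor. The map $g\mapsto A$ is a homomorphism. Since $A$ commutes with dilations,

$$\|A\|_{o,r}=r\|A\|_{o,1},\qquad \lim_{r\to\infty}r^{-1}\|g\|_{o,r}=\|A\|_{o,1}. \tag{3.1}$$

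Closeness of pointed spaces, and of maps between them, will refer to the pointed GH-topology. For compact groups acting on Alexandrov spaces, the splitting below is the basis of [BNS, Proposition 2.7]. Equivariant tangent cones under (0.3.2) are studied in [Wa3].

**Proposition 3.2.** *Given an admissible family $\mathcal C$, an integer $k\ge0$ and $\eta>0$, there is $\delta>0$ with the following property.*

*Let a $k$-dimensional simply connected nilpotent Lie group $N$ act properly and isometrically on a proper length space $Z$. Let $K\subset Z$ be compact. Suppose that $(r^{-1}Z,x)$ is $\delta$-close to a member of $\mathcal C$ for all $x\in K$ and $r\le\rho$.*

*Then there is $\rho'>0$ such that, for all $x\in K$ and $r\le\rho'$, the map*
$$(r^{-1}Z,x)\to(r^{-1}Z/N,\bar x)$$
*is $\eta$-close to a projection $\mathbb R^k\times C'\to C'$ with $\mathbb R^k\times C'\in\mathcal C$.*

*Proof.* It suffices to treat $N=\mathbb R$. In general, divide first by a central one-parameter subgroup, and apply induction to $N/\mathbb R$ acting on $Z/\mathbb R$, with the family $\mathcal C'$.

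Write the action as $\phi_t$. It is free, because it is proper. For $x\in K$ and $r\le\rho$, define

$$\tau(x,r)=\min\{t>0:\|\phi_t\|_{x,r}=\epsilon_0r\},\qquad \beta(x,r)=r^{-1}\max_{|t|\le\tau(x,r)}d(\phi_tx,x).$$

A small value of $\beta$ means that the action looks like a rotation at scale $r$. We show that this cannot persist as $r$ decreases. In Steps 1 and 2, all constants depend only on $\mathcal C$, unless stated otherwise.

*Step 1. For each $\kappa>0$ there is an integer $q(\kappa)$ such that, if $\delta$ is small in terms of $\kappa$, then $\|\phi_t\|_{x,r}\le\kappa r$ for $|t|\le\tau(x,r)/q(\kappa)$.*

Otherwise there are counterexamples with $\delta_j\to0$ and $t_j/\tau(x_j,r_j)\to0$. After rescaling by $r_j^{-1}$, the maps $\phi_{t_j}$ subconverge to a nontrivial isometry $g$ of a member of $\mathcal C$. Every power of $g$ satisfies $\|g^l\|_{o,1}\le\epsilon_0$. This contradicts admissibility.

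Put $q_1=q(\epsilon_0/2)$, $\lambda=1/(2q_1)$ and $q_2=q(\lambda\epsilon_0/2)$. For $\lambda r\le r'\le r$ we obtain

$$\tau(x,r')\ge\tau(x,r)/q_2,\qquad \beta(x,r')\ge\beta(x,r)/q_2. \tag{3.3}$$

The second inequality follows from the first and the subadditivity of $t\mapsto d(\phi_tx,x)$.

*Step 2. There is $\beta_1>0$ such that, for small $\delta$, we have $\beta(x,r)\ge\beta_1$ for all $x\in K$ and $r\le\rho_1$. Here $\rho_1>0$ may depend on the action and on $K$.*

We first claim that there is $\beta_0>0$ such that $\beta(x,r)\le\beta_0$ implies $\tau(x,\lambda r)\ge\tau(x,r)/q_1$.

If not, take counterexamples with $\delta_j\to0$ and $\beta(x_j,r_j)\to0$, and put $t_j=\tau(x_j,\lambda r_j)$. After rescaling by $r_j^{-1}$, the maps $\phi_{t_j}$ subconverge to an isometry $g$ fixing $o$. Step 1 gives $\|g\|_{o,1}\le\epsilon_0/2$, whereas $\|g\|_{o,\lambda}=\lambda\epsilon_0$. This contradicts (3.1).

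By the claim and subadditivity, $\beta(x,r)\le\beta_0$ implies

$$\beta(x,\lambda r)\ge\frac{\beta(x,r)}{\lambda q_1}=2\beta(x,r).$$

So along the scales $\lambda^l\rho$, the quantity $\beta$ at least doubles until it exceeds $\beta_0$. By (3.3), it never afterwards falls below $\beta_0/q_2$. Freeness and compactness give $\inf_K\beta(\cdot,\rho)>0$. Using (3.3) for the intermediate scales, we may take $\beta_1=\beta_0/q_2^2$.

Now suppose that the proposition fails. Then there are actions on spaces $Z_j$, with $\delta_j\to0$, and compact sets $K_j$ on which the conclusion fails at arbitrarily small scales. Let $\rho_j$ be the radius supplied by Step 2 for $Z_j$.

*Step 3. Let $x_j\in K_j$ and $s_j/\rho_j\to0$. Along a subsequence, $(s_j^{-1}Z_j,x_j)\to(C,o)\in\mathcal C$, and $\phi_{t\tau(x_j,s_j)}$ converges to a nontrivial one-parameter group of translations $\psi_t$.*

By Step 1, if $t_j\to0$, then every limit of $\phi_{t_j\tau(x_j,s_j)}$ fixes $B_1(o)$ pointwise. Such a limit is the identity, by admissibility. A diagonal argument therefore gives a continuous one-parameter group $\psi_t$, with convergence locally uniform in $t$. It satisfies $\|\psi_1\|_{o,1}=\epsilon_0$.

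Let $R=\lambda^{-l}$. By (3.3) we may assume that $\tau(x_j,Rs_j)/\tau(x_j,s_j)$ converges to a finite number $a_l$, for each $l$. The definition of $\tau$ and Step 2 give

$$\|\psi_t\|_{o,R}\le\epsilon_0R\quad(|t|<a_l),\qquad \max_{|t|\le a_l}d(\psi_to,o)\ge\beta_1R.$$

The second inequality forces $a_l\to\infty$. The first, with (3.1), then shows that the rotational parts $A_t$ of $\psi_t$ satisfy $\|A_t\|_{o,1}\le\epsilon_0$ for all $t$. They form a group, so they are trivial.

*Step 4. The limit group contains nothing else.*

Choose $x_j\in K_j$ and $r_j\le\rho_j/j$ at which the conclusion fails. Since the action is free and proper, we may take $r_j$ so small that

$$d(\phi_tx_j,x_j)\le jr_j\quad\Longrightarrow\quad|t|\le\tau(x_j,\rho_j/j).$$

Apply Step 3 at the scales $r_j$, obtaining $(C,o)$ and $\psi$. Suppose that $d(\phi_{t_j}x_j,x_j)=O(r_j)$. We claim that $|t_j|/\tau(x_j,r_j)$ is bounded.

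Assume instead that this ratio tends to infinity. Among the numbers $\lambda^l\rho_j/j$, $l\ge0$, let $s_j$ be the smallest with $s_j\ge r_j$ and $\tau(x_j,s_j)\ge|t_j|$. By (3.3), $s_j/r_j\to\infty$. Minimality and (3.3) then give

$$\tau(x_j,s_j)/q_2\le|t_j|\le\tau(x_j,s_j).$$

By Step 3 at the scales $s_j$, the ratio $d(\phi_{t_j}x_j,x_j)/s_j$ stays away from zero along a subsequence. This contradicts $d(\phi_{t_j}x_j,x_j)=O(r_j)$, and proves the claim.

Thus the equivariant limit of the $\mathbb R$-actions at the scales $r_j$ is exactly $\{\psi_t\}$. The quotient maps converge to a projection $C=\mathbb R\times C'\to C'$. This contradicts the choice of $x_j$ and $r_j$. ∎

**Corollary 3.4.** *Assume (0.1), and write $k=\dim G_0$ and $m=n-k$.*

(3.4.1) *For $x\in\tilde X$ and $r_j\to0$, the maps $(r_j^{-1}\tilde X,x)\to(r_j^{-1}Y,\bar x)$ subconverge to a projection $\mathbb R^k\times C'\to C'$.*

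(3.4.2) *If all points of a compact set $K\subset\tilde X$ are $(\delta,\rho)$-RP, then all points of its image in $Y$ are $(\Psi(\delta|n),\rho')$-RP of dimension $m$, for some $\rho'>0$.*

*Proof.* By (B1), Proposition 3.2 applies to $G_0$. For (3.4.1), take $K=\{x\}$ and let $\mathcal C$ be the family of tangent cones at $x$. For (3.4.2), take $\mathcal C=\{\mathbb R^n\}$. ∎

### 3.2. Reifenberg points in the universal cover

The next statement is [Ro, (1.11.2)]. We include a proof.

**Lemma 3.5.** *Under (0.1) and (0.3.2), there is $\rho_1=\rho_1(n,\rho,D)>0$ such that all points of $\tilde M_i$ are $(\delta,\rho_1)$-RP.*

*Proof.* Let $\tilde x\in\tilde M_i$ lie over $x\in M_i$, and let $(U,u)$ be the universal cover of $(B_\rho(x),x)$. Then $U$ is a normal covering of the component of the preimage of $B_\rho(x)$ that contains $\tilde x$. Call the deck group $L$.

By Theorem 1.2 and volume comparison, $Lu\cap B_{\rho/4}(u)$ has at most $\nu=\nu(n,\rho,D)$ points. Fix a small absolute constant $\eta$. If $\delta(n)$ is small, volume convergence and Bishop–Gromov give $r_0(n,\rho)<\rho/4$ such that all points of $B_{r_0}(u)$ are $(\eta,r_0)$-RP.

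Suppose that $1\ne\gamma\in L$ moves $u$ by less than $s=r_0/(100\nu)$. Two of the points $u,\gamma u,\dots,\gamma^\nu u$ coincide. So $\gamma$ has order at most $\nu$, and the orbit $\langle\gamma\rangle u$ has diameter at most $r_0/100$.

Let $z\in B_{r_0/2}(u)$ have a $\langle\gamma\rangle$-orbit $O$ of diameter $d\le r_0/100$. The function $R(w)=\max_{a\in O}d(w,a)$ is $\gamma$-invariant, and its minimum points lie in $\bar B_d(z)$. In Euclidean space, the corresponding function satisfies

$$R(w)^2\ge R(c)^2+|w-c|^2,$$

where $c$ is the circumcenter. Since $B_{10d}(z)$ is $10\eta d$-close to a Euclidean ball, any two minimum points of $R$ are within $d/2$ of each other.

Hence there is a point within $d$ of $z$ whose orbit has diameter at most $d/2$. Iterating from $z=u$ produces a fixed point of $\gamma$, which is impossible.

So every nontrivial element of $L$ moves $u$ by at least $s$. Thus $B_{s/4}(u)$ maps isometrically onto $B_{s/4}(\tilde x)$, and we take $\rho_1=s/4$. ∎

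### 3.3. Proof of Theorem A

We first show that $Y$ is a topological $m$-manifold. We may assume $m\ge1$.

*Case (0.3.1).* Both $\tilde X$ and $Y$ are Alexandrov spaces. Let $x\in\tilde X$ lie over $y\in Y$. By (3.4.1),

$$T_x\tilde X=\mathbb R^k\times T_yY.$$

Thus the space of directions $\Sigma_yY$ is obtained from $\Sigma_x\tilde X$ by passing to a space of directions $k$ times.

Kapovitch [Ka, Corollary 1.4] proved that every iterated space of directions of a non-collapsed limit of manifolds with a lower sectional curvature bound is homeomorphic to a sphere. By Theorem 1.2 this applies to $\tilde X$, so $\Sigma_yY\cong S^{m-1}$. By Perelman's conical neighborhood theorem [Pe], $y$ has a neighborhood homeomorphic to the cone on $\Sigma_yY$, that is, to $\mathbb R^m$. This use of [Ka] follows [BNS].

*Case (0.3.2).* By Lemma 3.5, all points of $\tilde X$ are $(\delta,\rho_1)$-RP. Apply (3.4.2) to a compact set meeting every $G$-orbit. It shows that all points of $Y$ are $(\Psi(\delta|n),\rho')$-RP.

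If $Q$ acts freely, then $Y\to X$ is isometric on balls of a uniform radius. So the same holds for $X$, after decreasing $\rho'$. For small $\delta(n)$, the Reifenberg theorem shows that these spaces are manifolds and gives (A3).

In both cases $Y$ is a manifold, and hence so is $\tilde X\cong Y\times\mathbb R^k$. By (B3) they are contractible. This proves (A1).

If $Q$ is torsion free, its finite isotropy groups are trivial. Conversely, if $Q$ acts freely, then $X$ is a closed aspherical manifold with fundamental group $Q$, so $Q$ is torsion free. Together with (B2), this proves (A2). ∎

## 4. Proof of Theorem C

*Proof of Theorem C.* Fix a small $\delta=\delta(n)$. Let $W\subset\tilde X$ be the open $G$-invariant set of points that have a neighborhood consisting of $(\delta,\rho)$-RP, for some $\rho>0$. By (3.4.2) and the Reifenberg theorem, $Y^\circ=W/G_0$ is an $m$-manifold.

We use the following consequence of (1.1.2). If $r_j\to0$ and $(r_j^{-1}\tilde X,x_j)$ converges to a space that is Euclidean near its base point, then $x_j\in W$ for large $j$.

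If $m\le1$, then (3.4.1) and (1.1.3) show that all tangent cones of $\tilde X$ are Euclidean. So $Y=Y^\circ$.

Let $m=2$. By the same two statements, every tangent cone of $Y$ is a cone over a circle.

We claim that the closed set $S=Y\setminus Y^\circ$ is discrete. Suppose that $y_j\in S\setminus\{y\}$ converge to $y$, and put $r_j=d(y_j,y)$. Choose lifts $x_j,x\in\tilde X$ with $d(x_j,x)=r_j$. By (3.4.1), after rescaling, $x_j$ subconverges to a point of $\mathbb R^{n-2}\times C(S^1)$ at distance one from the axis. The cone is Euclidean near that point. So $x_j\in W$ for large $j$, a contradiction.

Fix $y\in S$. Since the tangent cones at $y$ have connected cross sections, for small $s$ any two points at distance $s$ from $y$ can be joined in $B_{2s}(y)\setminus\{y\}$. Using geodesics toward $y$, we see that all small punctured balls about $y$ are connected. Hence the surface $Y^\circ$ is connected, and $y$ corresponds to a single isolated end of it.

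The surface $Y^\circ$ is planar. Otherwise it contains two simple closed curves with odd intersection number. Cutting $Y$ along one of them and gluing two copies crosswise gives a connected double cover of $Y$. This contradicts (1.5.3).

By the classification of noncompact surfaces [Ri], the end compactification of $Y^\circ$ is a sphere. So each point of $S$ has a disc neighborhood in $Y$.

In all cases $Y$ is a manifold. It is contractible by (B3), and hence homeomorphic to $\mathbb R^m$. The last assertion follows from (B2). ∎

We finish by showing that the hypothesis in (B3) cannot be dropped, even under a two-sided Ricci bound. The example places the standard conifold degeneration inside a torus.

**Example 4.1.** The manifold $T^*S^3\cong S^3\times\mathbb R^3$ carries a complete, asymptotically conical, Ricci-flat metric $g$ [St]. As $\epsilon\to0$, the metrics $\epsilon^2g$ converge to a cone over $S^3\times S^2$, smoothly away from the vertex.

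Take a standard $S^3$ inside a small ball of a flat $T^6$. Its tubular neighborhood is $S^3\times D^3$. Identify this neighborhood with the region $\{r\le2\}$ of $\epsilon^2g$, where $r$ is the cone radius, using a fixed identification on the collar $\{1\le r\le2\}$. On that collar, interpolate between $\epsilon^2g$ and the flat metric with a fixed cutoff function.

The resulting metrics on $T^6$ have uniformly bounded Ricci curvature and diameter. Their limit is homeomorphic to $T^6$ with the sphere $S^3$ collapsed to a point. Since that sphere is null-homotopic, the limit is homotopy equivalent to $T^6\vee S^4$, which is not aspherical. Products with shrinking flat tori give collapsing examples.
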